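# Quantum Goodness of Fit Testing with Collective and Adaptive Measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study tests of the hypothesis that a source emits a given $d$-dimensional state $\sigma$, when up to $k$ copies can be measured jointly. The divergence rate of Temme and Verstraete, which is at most one for single copies, is shown to be of order $1/(\|\sigma\|_\infty+k^{-1/2})$. We then optimize over all tests, including adaptive ones. For every full-rank $\sigma$, detecting a sufficiently small Frobenius deviation $\epsilon$ takes $\Theta\big(\sqrt{d(\operatorname{Tr}\sigma^2+k^{-1/2})}/\epsilon^2\big)$ copies. Detecting a trace norm deviation $\delta$ from the worst $\sigma$ takes

$$\Theta\left(\frac d{\delta^2}+\min\left\{\frac{d^{3/2}}{k^{1/4}\delta^2},\frac{d^2}{k\delta^4}\right\}\right)$$

copies, for all $d$, all $k$ and all $\delta$ below a universal constant. We also determine the corresponding number for fixed measurements and, within a factor $\ln d$, for randomized ones. Adaptivity is known not to help for single copies or for unrestricted measurements. In between, it can save a factor of at least order $d^{1/4}/\ln d$.

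## I. Introduction

An experimenter who claims to have prepared a state $\sigma$ has to support the claim with finitely many measurement outcomes. In classical statistics one would compare observed and predicted frequencies with Pearson's $\chi^2$ test. In quantum mechanics the measurement has to be chosen first, and this choice decides how many copies are consumed before a faulty source is exposed.

Temme and Verstraete [1] solved this design problem for one POVM repeated on single copies. They computed the best worst-case growth rate $\xi(\sigma)$ of the $\chi^2$ statistic and found $2/3\le\xi(\sigma)\le1$. Their test uses of order $d/(\xi\epsilon^2)$ copies to detect a deviation $\epsilon$ in Frobenius norm. They left open what entangled measurements can achieve. Since a laboratory can hold only a limited number $k$ of copies at a time, we ask the following.

1. How does the divergence rate depend on $k$ and on $\sigma$?
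2. How many copies does the best test need, if it may use any statistic and may adapt its measurements to earlier outcomes?
3. How much is lost if the measurements must be chosen in advance?

Most later work measures the deviation $\delta$ in trace norm and considers the worst $\sigma$. Unrestricted measurements need $\Theta(d/\delta^2)$ copies [2, 3]. Single-copy measurements need $\Theta(d^{3/2}/\delta^2)$ if they are randomized or adaptive [4–6], and $\Theta(d^2/\delta^2)$ if they are fixed [7]. The first lower bounds for intermediate $k$ appeared in [8].

The closest work is that of Wadhwa and Chen [9]. They give a fixed test with $d^2/(\sqrt k\delta^2)+d/\delta^2$ copies, up to logarithms, and show that it is nearly optimal among fixed tests when $\delta\lesssim d^{-2}k^{-3/2}$. For randomized non-adaptive tests they prove the lower bound $d^{3/2}/(k^{1/4}\delta^2)$ when $\delta\lesssim d^{-3/2}k^{-7/4}$, without a matching test. We show that this last rate is attained by an adaptive test and, in general, by no non-adaptive one. Our trace norm bounds impose no relation between $d$, $k$ and $\delta$, and they cover adaptive tests. We also remove the logarithms for fixed tests.

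Several ingredients come from neighbouring problems. The tradeoff for tomography was settled in [10–14]. From there we take the estimator of [11, 12], and the use of a log-Sobolev inequality together with additivity of the Fisher information [13]. For classical data under information constraints, Acharya et al. [15] bounded interactive tests by the operator and trace norms of an information matrix, and separated them from non-interactive tests, which are governed by its Frobenius norm. Our results have the same structure. Estimating first and then measuring along the estimate is familiar from private testing [16] and purity estimation [17, 18].

We work on $\mathbb C^d$ with $d\ge2$ and write $\pi=\mathbb 1/d$. Matrices carry the product $\langle X,Y\rangle=\operatorname{Tr}X^\dagger Y$, and $\|\cdot\|_p$ is the Schatten norm of a matrix or superoperator. We set

$$R_\rho(Y)=\tfrac12(\rho Y+Y\rho),\qquad\text{and for }\rho>0,\qquad \Omega_\rho=R_\rho^{-1},\quad \|X\|_\rho^2=\langle X,\Omega_\rho X\rangle .$$

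The symbols $\lesssim$ and $\asymp$ hide universal constants. For continuous POVMs, sums over outcomes are to be read as integrals.

## II. Goodness of fit for collective measurements

Let $\{E^x\}$ be a POVM on $k$ copies of a full-rank state $\rho$, with probabilities $p_x=\operatorname{Tr}E^x\rho^{\otimes k}$. Its Fisher information is the bilinear form

$$J_\rho(X,X')=\sum_x\frac{\partial_Xp_x\,\partial_{X'}p_x}{p_x}$$

on traceless Hermitian matrices, and we write $J_\rho(X)=J_\rho(X,X)$. The $\chi^2$ divergence between the outcome distributions of $\sigma+\epsilon X$ and $\sigma$ is $\epsilon^2J_\sigma(X)+O(\epsilon^3)$.

**Definition 1.** The $k$-copy divergence rate of a full-rank state $\sigma$ is

$$\xi_k(\sigma)=\frac1k\sup_{\{E^x\}}\ \min_{\|X\|_2=1}J_\sigma(X).$$

For $k=1$ this is the rate of [1]. We will often use the Braunstein–Caves inequality [19] (see also [1]). For any POVM, any state $\varsigma>0$ and any Hermitian $\Delta$,

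$$\sum_x\frac{(\operatorname{Tr}E^x\Delta)^2}{\operatorname{Tr}E^x\varsigma}\le\|\Delta\|_\varsigma^2,\qquad\text{and consequently}\qquad J_\rho(X)\le k\|X\|_\rho^2. \tag{1}$$

A general test measures at most $n$ copies, in blocks of size at most $k$, and keeps only classical information between blocks. We distinguish three classes.

- In a *fixed* test the POVMs are predetermined. Each may include its own independent randomness.
- In a *randomized* test they are drawn in advance from a joint distribution.
- In an *adaptive* test each block size and POVM may also depend on earlier outcomes.

A test *succeeds* if it accepts $\sigma$ with probability at least $0.9$ and rejects each alternative with probability at least $0.9$.

Let $n_k(\sigma,\epsilon)$ be the least $n$ for which an adaptive test succeeds against the alternatives $\|\rho-\sigma\|_2\ge\epsilon$. Let $N_{\rm fix}$, $N_{\rm ran}$ and $N_{\rm ad}$ be the least $n$ in each class against the alternatives $\|\rho-\sigma\|_1\ge\delta$, maximized over $\sigma$. These three numbers will be expressed through

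$$\mathcal N(r)=\frac d{\delta^2}\left(1+\min\Big\{r,\frac d{k\delta^2}\Big\}\right),\qquad r_{\rm fix}=\frac d{\sqrt k},\quad r_{\rm ran}=\frac d{\sqrt{d+k}},\quad r_{\rm ad}=\frac{\sqrt d}{k^{1/4}}. \tag{2}$$

Our tests use the following theorem of [11, 12]. There is a POVM on $k$ copies whose outcome is a Hermitian matrix $\hat\rho$ such that, for every state $\rho$, $\mathbb E\hat\rho=\rho$ and

$$\mathbb E\,\hat\rho\otimes\hat\rho=\frac{k-1}k\rho\otimes\rho+\frac1k(\rho\otimes\mathbb 1+\mathbb 1\otimes\rho)\,\mathrm{SWAP}+\frac{l}{k^2}\,\mathrm{SWAP}-L .$$

Here $l\le2\sqrt k$, and $L$ is a nonnegative combination of matrices $Y\otimes Y$ with $Y$ Hermitian. If $k$ divides $n$, the average of $n/k$ such outcomes therefore satisfies

$$\operatorname{Var}\langle Y,\hat\rho\rangle\le\frac1n\langle Y,VY\rangle,\qquad V=2R_\rho+2v,\qquad v=k^{-1/2}, \tag{3}$$

for all Hermitian $Y$.

Given a positive definite operator $W$ on the space of Hermitian matrices and a threshold $S_0$, the adaptive protocol is as follows.

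1. Spend $n$ copies, in blocks of $k$, to form the averaged estimate $\hat\rho$.
2. Compute the observable $Y=W(\hat\rho-\sigma)$.
3. Measure $Y$ on each of $n$ further copies. Let $T$ be the mean outcome minus $\operatorname{Tr}\sigma Y$.
4. Reject if $T\ge S_0/2$.

The fixed protocol replaces step 3 by forming a second, independent estimate $\hat\rho'$ and setting $T=\langle Y,\hat\rho'-\sigma\rangle$.

## III. Divergence rate and Fisher information

### A. Upper bound to the divergence rate

As in [13, 21], we attach to each outcome the state

$$\omega_x=\sqrt\rho^{\,\otimes k}E^x\sqrt\rho^{\,\otimes k}/p_x$$

and the sum $\mu_x$ of its $k$ single-copy marginals. Averaging over outcomes gives $\mathbb E\omega_x=\rho^{\otimes k}$. Differentiating $p_x$ along a traceless $X$ gives

$$\partial_X\ln p_x=\operatorname{Tr}XG_x,\qquad G_x=\rho^{-1/2}\mu_x\rho^{-1/2}-k\mathbb 1 .$$

We need a $k$-copy version of the Gill–Massar inequality [20] that is uniform in $\rho$. For $\rho\gtrsim\pi$ the next lemma follows, up to a constant, from [13], whose bound deteriorates with the smallest eigenvalue of $\rho$. Occupation numbers are used in a related way in [14].

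**Lemma 2.** *Let $\rho>0$, and let $X_a$ be traceless Hermitian matrices with $\|\sum_au_aX_a\|_\rho^2\le\sum_au_a^2$ for all real $u$. Every POVM on $k$ copies satisfies*

$$\sum_aJ_\rho(X_a)\le15\,d\,k^{3/2}.$$

*Proof.* We work in the eigenbasis of $\rho$, with eigenvalues $\lambda_\alpha$, and drop the index $x$. The norm dual to $\|\cdot\|_\rho$ is $(\operatorname{Tr}\rho G^2)^{1/2}$, so

$$\sum_aJ_\rho(X_a)\le\mathbb E\operatorname{Tr}\rho G^2=\sum_{\alpha,\beta}\frac{\lambda_\alpha+\lambda_\beta}2\,\mathbb E|G_{\alpha\beta}|^2. \tag{4}$$

We have $\operatorname{Tr}\rho G=0$ and $\|X-\rho\operatorname{Tr}X\|_\rho\le\|X\|_\rho$. Hence (1) gives $\mathbb E(\operatorname{Tr}XG)^2\le k\|X\|_\rho^2$ for every Hermitian $X$. Taking for $X$ the Hermitian and anti-Hermitian parts of $|\alpha\rangle\langle\beta|$, the latter multiplied by $i$, shows that each term of (4) is at most $k$.

Put $m=\lceil4\sqrt k\rceil$ and call $\alpha$ *light* if $\lambda_\alpha\le1/m$. At most $m-1$ indices are not light. The terms that are diagonal or contain such an index thus contribute at most $(2m-1)dk$. The remaining terms add up to

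$$\sum_{\beta\text{ light}}\frac1{\lambda_\beta}\,\mathbb E\sum_{\alpha\text{ light},\ \alpha\ne\beta}|\mu_{\alpha\beta}|^2. \tag{5}$$

For a given outcome, the inner sum equals $|\langle\beta|\mu|\phi\rangle|^2$ for some unit vector $\phi\perp\beta$ in the light subspace. With $A=\sum_i|\phi\rangle\langle\beta|_i$, this is $|\operatorname{Tr}\omega A|^2\le\operatorname{Tr}\omega A^\dagger A$. On each pair of copies,

$$|\beta\phi\rangle\langle\phi\beta|+|\phi\beta\rangle\langle\beta\phi|\le|\beta\phi\rangle\langle\beta\phi|+|\phi\beta\rangle\langle\phi\beta| .$$

Therefore

$$A^\dagger A\le\sum_i|\beta\rangle\langle\beta|_i\otimes(1+n_\phi),$$

where $n_\phi=\sum_{i'\ne i}|\phi\rangle\langle\phi|_{i'}$ acts on the other $k-1$ copies.

We now remove the dependence on $\phi$, and hence on the outcome. Let $Z$ be the sum, over all $m$-element sets of these $k-1$ copies, of the projector onto the symmetric $m$-th power of the light subspace. The operator $\binom{n_\phi}m$ is the corresponding sum of $|\phi\rangle\langle\phi|^{\otimes m}$. As $n_\phi$ has nonnegative integer spectrum,

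$$1+n_\phi\le m+\binom{n_\phi}m\le m+Z .$$

Expand each symmetric projector in permutations. A cycle of length $c$ contributes $\sum_{\text{light}}\lambda_\alpha^c\le m^{1-c}$. The generating function for the number of cycles then gives

$$\operatorname{Tr}\rho^{\otimes(k-1)}Z\le\binom km\frac1{m!}\prod_{i=0}^{m-1}\Big(1+\frac im\Big)\le\Big(\frac{2e^2k}{m^2}\Big)^m\le1 .$$

Since $\mathbb E\omega=\rho^{\otimes k}$, the expectation in (5) is at most $k\lambda_\beta(m+1)$. Altogether (4) is at most $3mdk\le15dk^{3/2}$. ∎

Let $\lambda_1\ge\lambda_2\ge\dots$ now be the eigenvalues of $\sigma$. For each pair $\alpha<\beta$ take the matrices $|\alpha\rangle\langle\beta|+|\beta\rangle\langle\alpha|$ and $i|\alpha\rangle\langle\beta|-i|\beta\rangle\langle\alpha|$, normalized in $\|\cdot\|_\sigma$. The resulting family $X_a$ is orthogonal in both inner products. The numbers $\ell_a=\|X_a\|_2^2=(\lambda_\alpha+\lambda_\beta)/2$ obey

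$$\sum_a\ell_a=d-1,\qquad\sum_a\ell_a^2\ge\frac{d-1}2\operatorname{Tr}\sigma^2. \tag{6}$$

Lemma 2 gives $k\xi_k(d-1)\le15dk^{3/2}$, so $\xi_k\le30\sqrt k$. Inequality (1) for the pair $(1,2)$ gives $\xi_k\le2/\lambda_1$.

### B. Lower bound to the divergence rate

Let $X$ be traceless with $\|X\|_2=1$, and apply the estimator (3) to one block. The mean of $\langle X,\hat\rho\rangle$ has derivative one along $X$. Its variance at $\sigma$ is at most $2(\lambda_1+v)/k$. The Cramér–Rao inequality yields $J_\sigma(X)\ge k/(2\lambda_1+2v)$. Together with the upper bounds, this answers the first question.

**Theorem 3.** *For every $k$ and every full-rank state $\sigma$ with largest eigenvalue $\lambda_1$,*

$$\frac{1}{2(\lambda_1+k^{-1/2})}\le\xi_k(\sigma)\le\frac{32}{\lambda_1+k^{-1/2}} .$$

## IV. Number of copies and optimal test

### A. Upper bound to the number of copies

Define $\Gamma=\sqrt{d(\operatorname{Tr}\sigma^2+k^{-1/2})}$, and note that $\Gamma\ge1$.

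**Lemma 4.** *For every $\sigma$, $k$ and $\epsilon$,*

$$n_k(\sigma,\epsilon)\lesssim\Gamma/\epsilon^2+\sqrt d/\epsilon+k .$$

*For $\delta\le1$, each of the three classes satisfies $N\lesssim\mathcal N(r)$ with the corresponding $r$ from (2).*

*Proof.* Put $X=\rho-\sigma$ and $S=\langle X,WX\rangle$. Given $Y$, the statistic $T$ has mean $\langle Y,X\rangle$ and variance at most $\langle Y,UY\rangle/n$. Here $U=R_\rho$ for the adaptive protocol and $U=V$ for the fixed one. Thus $\mathbb ET=S$. As $U\le V$, the law of total variance and (3) give

$$\operatorname{Var}T\le\frac2n\langle WX,VWX\rangle+\frac1{n^2}\operatorname{Tr}[WUWV]. \tag{7}$$

By Chebyshev's inequality, the test succeeds if every alternative has $S\ge S_0$ and every state has $\operatorname{Var}T\le\max(S,S_0)^2/40$.

*Frobenius norm.* Use the adaptive protocol with $W$ the identity and $S_0=\epsilon^2$. We have $V\le4$, $\operatorname{Tr}R_\rho=d$ and $\operatorname{Tr}R_\rho^2\le d\operatorname{Tr}\rho^2\le2d(\operatorname{Tr}\sigma^2+S)$. Hence

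$$\operatorname{Var}T\le8S/n+4(\Gamma^2+dS)/n^2 .$$

This proves the first claim. The term $k$ accounts for rounding $n$ to a multiple of $k$.

*Trace norm.* Let $r$ be $r_{\rm ad}$ or $r_{\rm fix}$, according to the protocol. Set

$$q=(1+r)/d,\qquad\tilde\sigma=\sigma+q\mathbb 1,\qquad W=\Omega_{\tilde\sigma},$$

so that $W\le1/q\le d$. By Cauchy–Schwarz, $\|X\|_1=\langle X,\operatorname{sign}X\rangle\le\sqrt{S\operatorname{Tr}\tilde\sigma}$. We may therefore take $S_0=\delta^2/(2+r)$.

Consider $K=W^{1/2}R_\rho W^{1/2}$, and split $R_\rho=R_\sigma+R_X$. The part coming from $R_\sigma$ lies between $0$ and $1$, so its Frobenius norm is at most $d$. The map $R_X$ is the average of left and right multiplication by $X$. In the eigenbasis of $\tilde\sigma$, either one has, after conjugation with $W^{1/2}$, squared Frobenius norm

$$\sum_{\alpha,\beta,\gamma}\frac{4|X_{\alpha\beta}|^2}{(\tilde\lambda_\alpha+\tilde\lambda_\gamma)(\tilde\lambda_\beta+\tilde\lambda_\gamma)}\le\frac{2d}q\sum_{\alpha,\beta}\frac{2|X_{\alpha\beta}|^2}{\tilde\lambda_\alpha+\tilde\lambda_\beta}\le2d^2S .$$

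So $\|K\|_2\le h:=d(1+\sqrt{2S})$. In particular,

$$\langle WX,VWX\rangle\le2(h+v/q)S\le4hS .$$

In the adaptive protocol $q^2\ge v/d$, which gives

$$\operatorname{Tr}[WR_\rho WV]=2\|K\|_2^2+2v\operatorname{Tr}[W^2R_\rho]\le2h^2+2vd/q^2\le4h^2 .$$

In the fixed protocol $q\ge v$, which gives

$$\operatorname{Tr}[WVWV]=\|2K+2vW\|_2^2\le(2h+2vd/q)^2\le16h^2 .$$

In both cases $\operatorname{Var}T\le8hS/n+16h^2/n^2$. Since $h/\max(S,S_0)\le3d/S_0$, the test succeeds with $O(d(1+r)/\delta^2+k)$ copies.

Two known tests supply the remaining branches of (2). Repeating the measurement of [3] on blocks of $k$ copies is a fixed test with $O(d/\delta^2+d^2/(k\delta^4))$ copies [9]. It also covers $k>d/\delta^2$, the only case in which the rounding term matters. Randomized single-copy measurements succeed with $O(d^{3/2}/\delta^2)$ copies for every $\sigma$ [5]. As $r_{\rm ran}\asymp\min(\sqrt d,r_{\rm fix})$, the lemma follows. ∎

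### B. Lower bound for adaptive tests

An adaptive test can aim its measurement at the deviation only as well as it has learned the deviation. We express this through a coupling of posterior and prior, whose cost is controlled by the Fisher information collected so far.

**Lemma 5.** *Let $\sigma>0$, let $g$ be a standard Gaussian vector, and let $g\mapsto\rho_g$ be a Lipschitz family of states with $\rho_g\ge\sigma/2$. Suppose that $\rho_g$ is an alternative with probability at least $0.9$. Let $w_a,B,b\ge0$ satisfy, for all $j\le k$:*

*(a) $\|\rho_g-\rho_{g'}\|_\sigma^2\le\sum_aw_a(g_a-g'_a)^2$ for all $g,g'$;*

*(b) $\sum_aw_aJ_{\rho_g}(\partial_a\rho_g)\le jB$ for almost all $g$ and all POVMs on $j$ copies;*

*(c) $\|\mathbb E\rho_g^{\otimes j}-\sigma^{\otimes j}\|_{\sigma^{\otimes j}}^2\le jb$.*

*Then every successful adaptive test has $n^2B+2nb\ge1/15$. In particular, $n\gtrsim\min(B^{-1/2},b^{-1})$.*

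*Proof.* Fix the internal randomness of the test. Add empty rounds so that there are exactly $n$ rounds, with block sizes $j_t$ and outcomes $x_t$. Let $P_g$ and $Q$ be the laws of the record under $\rho_g$ and $\sigma$, and let $P=\mathbb EP_g$. Unmarked expectations refer to the joint law in which the record is drawn from $P_g$.

*Step 1: collected information.* Define

$$\Phi_t=\sum_aw_a\big(\partial_a\ln P_g(x_1,\dots,x_t)\big)^2 .$$

For fixed $g$, each logarithmic derivative is a martingale in $t$. Its increments have conditional variance $J_{\rho_g}(\partial_a\rho_g)$, evaluated for the POVM of that round. Hence $\Phi_t$ is a submartingale, and (b) gives $\mathbb E\Phi_n\le nB$.

*Step 2: a coupling.* Let $\gamma$ be the Gaussian prior and $\nu=f\gamma$ the posterior before round $t$. The density $f\propto P_g(x_1,\dots,x_{t-1})$ is Lipschitz, bounded, and bounded away from zero.

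In one dimension, the inequalities of Talagrand and Gross [22] state that $\mathcal W_2^2(\nu,\gamma)\le2D(\nu\|\gamma)\le\mathbb E_\nu((\ln f)')^2$, where $\mathcal W_2$ is the quadratic transport distance. We apply them successively to the law of $g_a$ given $g_1,\dots,g_{a-1}$ under $\nu$, using the monotone transport map. Each image $g'_a$ is standard normal conditionally on the earlier coordinates, so $g'\sim\gamma$. If $f_a$ denotes the Gaussian average of $f$ over the coordinates after $a$, then in this coupling

$$\mathbb E_\nu(g_a-g'_a)^2\le\mathbb E_\nu(\partial_a\ln f_a)^2\le\mathbb E_\nu(\partial_a\ln f)^2. \tag{8}$$

The last step is Jensen's inequality, because $\partial_a\ln f_a=\mathbb E_\nu[\partial_a\ln f\mid g_1,\dots,g_a]$.

*Step 3: one round.* Write $H^2(p,p')=\sum_x(\sqrt{p_x}-\sqrt{p'_x})^2$. Let $p_g$ and $p_\sigma$ be the outcome distributions in round $t$, and let $p_\nu$ and $p_\gamma$ be the mixtures of $p_g$.

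Every state on the segment from $\rho_g$ to $\rho_{g'}$ dominates $\sigma/2$. Along the segment, the squared speed of the vector $\sqrt p$ is a quarter of the Fisher information. By (1),

$$H^2(p_g,p_{g'})\le\tfrac12j_t\|\rho_g-\rho_{g'}\|_\sigma^2 .$$

Joint convexity of $H^2$, together with (a) and (8), gives $H^2(p_\nu,p_\gamma)\le\frac12j_t\mathbb E_\nu\Phi_{t-1}$. Since $H^2\le\chi^2$, (1) and (c) give $H^2(p_\gamma,p_\sigma)\le j_tb$. Thus

$$H_t^2:=H^2(p_\nu,p_\sigma)\le j_t\,\mathbb E_\nu\Phi_{t-1}+2j_tb .$$

The size $j_t$ is determined before round $t$, so $\mathbb Ej_t\Phi_{t-1}\le\mathbb Ej_t\Phi_n$. Using $\sum_tj_t\le n$, we obtain

$$\mathbb E\sum_tH_t^2\le n^2B+2nb. \tag{9}$$

*Step 4: the whole record.* This step is a form of the approximate subadditivity of the Hellinger distance [23]. Let $\zeta_t=\sqrt{Q/P}$, evaluated on the first $t$ outcomes. Conditionally on the past, $\zeta_t^2$ has mean $\zeta_{t-1}^2$ and $\zeta_t$ has mean $\zeta_{t-1}(1-H_t^2/2)$. Hence

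$$\mathbb E[(1-\zeta_t)^2\mid x_1,\dots,x_{t-1}]=(1-\zeta_{t-1})^2+\zeta_{t-1}H_t^2 .$$

Stop at the first $t$ with $|1-\zeta_t|\ge1/2$. Summing up to this time and using (9) gives

$$\tfrac14P(\text{stop})\le\tfrac32(n^2B+2nb).$$

On records that never stop, $P\le4Q$. Therefore

$$P(\text{reject})\le4Q(\text{reject})+6(n^2B+2nb).$$

This inequality survives averaging over the internal randomness. A successful test has $P(\text{reject})\ge0.81$ and $Q(\text{reject})\le0.1$, which proves the claim. ∎

We first apply the lemma in the Pitman regime of [1], where $\sigma$ and $k$ are fixed and $\epsilon\to0$. With the matrices $X_a$ of (6), take

$$\rho_g=\sigma+\sum_a\sqrt{w_a}\,\sin(g_a)X_a,\qquad\sum_aw_a\ell_a=2\epsilon^2/c_0 .$$

Here $c_0>0$ is a constant with $\Pr(\sin^2g_a<c_0)\le1/20$. By Markov's inequality, with probability at least $0.9$ the indices with $\sin^2g_a<c_0$ carry at most half of the weight $\sum_aw_a\ell_a$. In that case $\|\rho_g-\sigma\|_2\ge\epsilon$.

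Condition (a) holds, and $\rho_g\ge\sigma/2$ for small $\epsilon$. Since $\mathbb E\rho_g=\sigma$, the difference in (c) is $O(\epsilon^2)$. So $b=O(\epsilon^4)$, with a constant depending on $\sigma$ and $k$. We make two choices of weights, and use $\|\cdot\|_{\rho_g}^2\le2\|\cdot\|_\sigma^2$ and (6) in both.

- For constant weights $w_a=w$, Lemma 2 gives $B=30w^2d\sqrt k\lesssim\epsilon^4\sqrt k/d$.
- For $w_a\propto\ell_a$, inequality (1) gives $B=2\sum_aw_a^2\lesssim\epsilon^4/(d\operatorname{Tr}\sigma^2)$.

For small $\epsilon$ the minimum in Lemma 5 is $B^{-1/2}$. The better of the two choices then matches Lemma 4.

**Theorem 6.** *For every full-rank $\sigma$ and every $k$ there is an $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$,*

$$n_k(\sigma,\epsilon)\asymp\frac{\sqrt{d\,(\operatorname{Tr}\sigma^2+k^{-1/2})}}{\epsilon^2}.$$

*The implied constants do not depend on $\sigma$, $d$ or $k$.*

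For the trace norm we take $\sigma=\pi$ and keep track of $b$. Let $\mathcal V$ be a space of traceless Hermitian matrices of dimension at least $(d^2-1)/2$, and let $g$ be a standard Gaussian vector in $\mathcal V$.

The matrix $g$ is a conditional expectation of a GUE matrix with entries of variance one, so $\mathbb E\|g\|_\infty\lesssim\sqrt d$. Hence there is a universal $C_0$ such that, with probability at least $0.9$, both $\|g\|_\infty\le C_0\sqrt d$ and $\|g\|_2^2\ge d^2/C_0$. On this event,

$$\|g\|_1\ge\|g\|_2^2/\|g\|_\infty\ge d^{3/2}/C_0^2 .$$

Let $\Pi$ be the nearest-point projection onto the symmetric convex set $\{Y\in\mathcal V:\|Y\|_\infty\le C_0\sqrt d\}$. It is odd and $1$-Lipschitz. Define

$$\rho_g=\pi+X,\qquad X=s\,\Pi(g),\qquad s=C_0^2\,\delta\,d^{-3/2}. \tag{10}$$

Then $\|X\|_1\ge\delta$ with probability at least $0.9$. For $\delta\le\delta_0:=1/(2C_0^3)$ we always have $\|X\|_\infty\le1/(2d)$, so $\rho_g\ge\pi/2$.

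Gaussian concentration for Lipschitz functions of mean zero [22] gives

$$\mathbb Ee^{\langle Y,X\rangle}\le e^{s^2\|Y\|_2^2/2}=\mathbb Ee^{s\langle Y,g\rangle}\qquad(Y\in\mathcal V). \tag{11}$$

Let $X'$ be an independent copy of $X$ and put $z=d\langle X,X'\rangle$, so that $|z|\le1/4$. Since $\|X'\|_2\le C_0sd$, (11) implies

$$\mathbb Ee^{tz}\le e^{t^2\eta^2/2}\quad(t\in\mathbb R),\qquad\eta=C_0s^2d^2\asymp\delta^2/d. \tag{12}$$

For every $j$ it follows that

$$\|\mathbb E\rho_g^{\otimes j}-\pi^{\otimes j}\|_{\pi^{\otimes j}}^2=\mathbb E(1+z)^j-1\le e^{j^2\eta^2/2}-1. \tag{13}$$

A successful test separates $P$ from $Q$ by at least $0.7$ in total variation, which forces $\chi^2(P\|Q)\ge1$. Using (1) and (13) with $j=n$ recovers the bound $n\gtrsim d/\delta^2$ of [2]. If $k\eta>1$, this is already of order $\mathcal N(r)$ for every $r$.

If $k\eta\le1$, then (13) gives (c) with $b=k\eta^2\asymp k\delta^4/d^2$. Condition (a) holds with $w_a=ds^2$. Lemma 2 gives (b) with $B=30d^3s^4\sqrt k\asymp\delta^4\sqrt k/d^3$. Lemma 5, combined with $n\gtrsim d/\delta^2$, now yields

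$$N_{\rm ad}\gtrsim\mathcal N(r_{\rm ad}). \tag{14}$$

### C. Lower bound for non-adaptive tests

Without adaptivity, the relevant quantity is the Frobenius norm of the Fisher matrix, as in [7, 9, 15]. To treat all $\delta\le\delta_0$, we bound the higher orders of $(\pi+X)^{\otimes j}$ together, by comparing positive kernels.

**Lemma 7.** *Let $\delta\le\delta_0$, and consider a fixed list of POVMs on blocks of size at most $k$, using at most $n$ copies. Let $J$ be the sum of their Fisher matrices at $\pi$, and let $J_{\mathcal V}$ be its compression to $\mathcal V$. If $\chi^2(P\|Q)\ge1$ for the prior (10), then*

$$\|J_{\mathcal V}\|_2\gtrsim d^3/\delta^2\qquad\text{or}\qquad n\gtrsim d^2/(k\delta^4).$$

*Proof.* Let $p_X$ denote the outcome distribution of a given block on $\pi+X$. Independence of the blocks gives

$$1+\chi^2=\mathbb E\prod_tK_t(X,X'),\qquad K_t(X,X')=\sum_x\frac{p_X(x)p_{X'}(x)}{p_0(x)}\quad\text{for block }t .$$

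Write $K\preceq K'$ if $K'-K$ is a positive semidefinite kernel. This implies $\mathbb EK\le\mathbb EK'$. By the Schur product theorem, the order is preserved under products of positive semidefinite kernels.

For a block of size $j$, expand $(\pi+X)^{\otimes j}$ into $\pi^{\otimes j}$, a linear term, and a remainder $D_X$. Correspondingly, $p_X/p_0=1+u_X+\tilde u_X$, where both $u_X$ and $\tilde u_X$ have mean zero under $p_0$.

The Gram kernel of $u$ in $L^2(p_0)$ is the Fisher form $J_t$ of the block. By (1), applied to real linear combinations of the $D_X$, the Gram kernel of $\tilde u$ is dominated by

$$d^j\operatorname{Tr}D_XD_{X'}=(1+z)^j-1-jz\preceq\varphi(jz),\qquad\varphi(y)=e^y-1-y .$$

The equality holds because $X$ and $X'$ are traceless. The parallelogram identity then gives

$$K_t\preceq1+2J_t+2\varphi(jz)\preceq e^{2J_t}\big(1+2\varphi(jz)\big),$$

where the exponential is taken pointwise.

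Multiply over the blocks and take expectations. We have $1+2\varphi(y)\le e^{2y^2}$ for all real $y$: use $\varphi(y)\le y^2$ for $y\le1$, and $2e^y\le e^{2y}$ for $y\ge1$. With $\sum_tj_t^2\le nk$ and Cauchy–Schwarz,

$$(1+\chi^2)^2\le\mathbb Ee^{4J(X,X')}\ \mathbb Ee^{4nkz^2}.$$

By (11), used twice, the first factor can only grow when $X,X'$ are replaced by $sg,sg'$. It then equals $\det(1-16s^4J_{\mathcal V}^2)^{-1/2}$. The second factor is bounded by writing $e^{4nkz^2}$ as a Gaussian average of $e^{tz}$ and using (12). Thus

$$4\le\big(1-16s^4\|J_{\mathcal V}\|_2^2\big)^{-1/2}\big(1-8nk\eta^2\big)^{-1/2}$$

whenever both brackets are positive. So one of $s^4\|J_{\mathcal V}\|_2^2$ and $nk\eta^2$ exceeds a universal constant. ∎

For a fixed test, $\mathcal V$ may depend on the measurements, as in [7, 9]. Lemma 2 gives $\operatorname{Tr}J\le15d^2n\sqrt k$. Let $\mathcal V$ be spanned by the eigenvectors of the $\lceil(d^2-1)/2\rceil$ smallest eigenvalues of $J$. Each of these eigenvalues is at most $2\operatorname{Tr}J/(d^2-1)\le40n\sqrt k$, so $\|J_{\mathcal V}\|_2\le40dn\sqrt k$. Lemma 7 and $n\gtrsim d/\delta^2$ give

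$$N_{\rm fix}\gtrsim\mathcal N(r_{\rm fix}). \tag{15}$$

For a randomized test, $\mathcal V$ must be chosen first, and we need the norm of the whole Fisher matrix. Bounding it by the trace and the operator norm only reproduces (14). The next lemma improves on this by a monogamy argument in the spirit of [24]: one $d$-level system cannot be strongly correlated with each of $k$ independent systems.

**Lemma 8.** *Let $\Lambda=\ln d/\max\{1,\ln(d/k)\}$. Every POVM on $k$ copies satisfies*

$$\|J_\pi\|_2\le6\,dk\,\Lambda\sqrt{d+k}.$$

*Proof.* Let $\tau$ denote the normalized trace on any space. Put $\bar\omega_x=\mu_x/k$, so that $G_x=k(d\bar\omega_x-\mathbb 1)$ and $\mathbb E\bar\omega_x=\pi$. Define

$$\kappa=k^{-2}\,\mathbb E\,G_x\otimes G_x=d^2\,\mathbb E\,\bar\omega_x\otimes\bar\omega_x-\mathbb 1 .$$

For independent outcomes $x,x'$,

$$\|J_\pi\|_2^2=\mathbb E(\operatorname{Tr}G_xG_{x'})^2=d^2k^4\tau(\kappa^2).$$

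Set $c=\max\{1,\ln(d/k)\}$, $\theta=2e^c$ and $u=\Lambda/k$. We claim that, for Hermitian $F$ on $\mathbb C^d\otimes\mathbb C^d$ and $M$ on $\mathbb C^d$,

$$F\le M\otimes\mathbb 1\ \text{ and }\ M\ge\theta\mathbb 1\quad\Longrightarrow\quad\tau(\kappa F)\le u\,\tau(M)+\tfrac12\tau(F^2). \tag{16}$$

To see this, let $\hat M=M/\operatorname{Tr}M$. Consider the state of an ancilla and the $k$ copies given by

$$\Psi=d\;\mathbb E\big[\hat M^{1/2}\bar\omega_x\hat M^{1/2}\otimes\omega_x\big].$$

Its ancilla marginal is $\hat M$. Since $\bar\omega_x\le\mathbb 1$, we have $\Psi\le d\,\hat M\otimes\pi^{\otimes k}$. The relative entropy therefore satisfies $D(\Psi\|\hat M\otimes\pi^{\otimes k})\le\ln d$.

By strong subadditivity, this relative entropy is at least $\sum_iD(\Psi_i\|\hat M\otimes\pi)$, where $\Psi_i$ is the marginal on the ancilla and copy $i$. The average of these marginals is $\bar\Psi=d^{-1}\hat M^{1/2}(\mathbb 1+\kappa)\hat M^{1/2}$, with $\hat M$ acting on the first factor. Convexity gives

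$$D(\bar\Psi\|\hat M\otimes\pi)\le(\ln d)/k .$$

Now measure $Y=cM^{-1/2}FM^{-1/2}$, which satisfies $Y\le c$. Data processing, the classical variational formula for relative entropy, and $\ln y\le y-1$ give

$$\operatorname{Tr}(\bar\Psi-\hat M\otimes\pi)Y\le\frac{\ln d}k+\operatorname{Tr}(\hat M\otimes\pi)\varphi(Y).$$

The left side equals $c\,\tau(\kappa F)/\tau(M)$. Since $\varphi(y)/y^2$ is increasing, $\varphi(Y)\le e^cY^2/c^2$. The last term is thus at most

$$\frac{e^c\,\tau(FM^{-1}F)}{\tau(M)}\le\frac{\tau(F^2)}{2\tau(M)} .$$

Multiplying by $\tau(M)/c$ and using $c\ge1$ proves (16). The same proof, with $\bar\omega_x^{\mathsf T}$ on the ancilla, shows that (16) also holds for the partial transpose $\kappa^{\mathsf T_1}$.

Split $\kappa$ spectrally into $\kappa_<=\min(\kappa,\theta)$ and $\kappa_>=(\kappa-\theta)_+$. Taking $F=\kappa_<$ and $M=\theta\mathbb 1$ in (16) gives

$$\tau(\kappa\kappa_<)=\tau(\kappa_<^2)+\theta\,\tau(\kappa_>)\le\theta u+\tfrac12\tau(\kappa_<^2).$$

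Hence $\tau(\kappa_>)\le u$ and $\tau(\kappa\kappa_<)\le2\theta u$.

For the large eigenvalues we use that every $A\ge0$ on $\mathbb C^d\otimes\mathbb C^d$ satisfies

$$A^{\mathsf T_1}\le(\operatorname{Tr}_2A)^{\mathsf T}\otimes\mathbb 1 .$$

By linearity it suffices to check this for $A=|\psi\rangle\langle\psi|$ with $\psi=(C\otimes\mathbb 1)\sum_\alpha|\alpha\alpha\rangle$. In that case $A^{\mathsf T_1}=(\bar C\otimes\mathbb 1)\,\mathrm{SWAP}\,(C^{\mathsf T}\otimes\mathbb 1)$, and $\mathrm{SWAP}\le\mathbb 1$.

We may therefore apply the transposed form of (16) with $F=\kappa_>^{\mathsf T_1}$ and $M=(\operatorname{Tr}_2\kappa_>)^{\mathsf T}+\theta\mathbb 1$. Here $\tau(M)=d\,\tau(\kappa_>)+\theta\le du+\theta$. Partial transposition preserves the inner product, so

$$\tau(\kappa\kappa_>)\le u(du+\theta)+\tfrac12\tau(\kappa_>^2).$$

As $\tau(\kappa_>^2)\le\tau(\kappa\kappa_>)$, this gives $\tau(\kappa\kappa_>)\le2u(du+\theta)$. Adding the two parts and using $\Lambda\ge\ln2$,

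$$k^2\tau(\kappa^2)\le4\theta k\Lambda+2d\Lambda^2=8\Lambda\max(ek,d)+2d\Lambda^2\le36\Lambda^2(d+k).\qquad∎$$

Now let $\mathcal V$ be the space of all traceless Hermitian matrices. For some value of its randomness, a successful randomized test separates $P$ from $Q$ by at least $0.7$, so Lemma 7 applies. The factor $\Lambda\sqrt{d+k}$ is nondecreasing in $k$. Summing Lemma 8 over the blocks therefore gives $\|J\|_2\le6dn\Lambda\sqrt{d+k}$, and hence $N_{\rm ran}\gtrsim\mathcal N(r_{\rm ran}/\Lambda)$. With Lemma 4, (14) and (15), this establishes our main result.

**Theorem 9.** *There is a universal $\delta_0>0$ such that, for all $d\ge2$, $k\ge1$ and $0<\delta\le\delta_0$,*

$$N_{\rm ad}\asymp\frac d{\delta^2}+\min\left\{\frac{d^{3/2}}{k^{1/4}\delta^2},\frac{d^2}{k\delta^4}\right\},$$

$$N_{\rm fix}\asymp\frac d{\delta^2}+\min\left\{\frac{d^2}{\sqrt k\,\delta^2},\frac{d^2}{k\delta^4}\right\},$$

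$$\frac d{\delta^2}+\min\left\{\frac{d^2}{\Lambda\sqrt{d+k}\,\delta^2},\frac{d^2}{k\delta^4}\right\}\lesssim N_{\rm ran}\lesssim\frac d{\delta^2}+\min\left\{\frac{d^2}{\sqrt{d+k}\,\delta^2},\frac{d^2}{k\delta^4}\right\}.$$

*Here $\Lambda\le\ln d$ always, and $\Lambda\le1/\beta$ if $k\le d^{1-\beta}$ with $\beta>0$. All lower bounds hold for the maximally mixed state. The adaptive rate is attained with at most one round of feedback.*

### D. Examples

For the maximally mixed state, Theorems 3 and 6 give $\xi_k\asymp\min(\sqrt k,d)$ and, for small $\epsilon$,

$$n_k(\pi,\epsilon)\asymp\frac1{\epsilon^2}\sqrt{\frac d{\xi_k}} .$$

The prefactor is the square root of the one in the count $d/(\xi\epsilon^2)$ of [1]. It falls to order one at $k=d^2$.

If a full-rank $\sigma$ has an eigenvalue of order one, then $\xi_k\asymp1$ and $n_k\asymp\sqrt d/\epsilon^2$ for every fixed $k$. Unrestricted measurements need only $O(1/\epsilon^2)$ copies [3]. For such states in large dimension, the limits $k\to\infty$ and $\epsilon\to0$ do not commute.

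At constant $\delta\le\delta_0$, Theorem 9 gives the following orders of growth.

| Block size $k$ | Fixed | Randomized | Adaptive |
|---|---|---|---|
| $1$ | $d^2$ | $d^{3/2}$ | $d^{3/2}$ |
| $d^{1/2}$ | $d^{3/2}$ | $d^{3/2}$ | $d^{11/8}$ |
| $d^{2/3}$ | $d^{4/3}$ | $d^{4/3}$ | $d^{4/3}$ |
| $d$ | $d$ | $d$ | $d$ |

The separation is larger at high precision. For $k=d$ and $\delta\le\min(\delta_0,d^{-1/4})$, an adaptive test needs $\Theta(d^{5/4}/\delta^2)$ copies. Every non-adaptive test needs at least of order $d^{3/2}/(\delta^2\ln d)$.

## V. Discussion

We have determined, up to universal constants, how many copies a goodness of fit test needs when it can measure $k$ copies at a time. In the worst case, one of two tests is always optimal: the two-stage protocol of Section II, or the repeated swap statistic of [3].

Entanglement and feedback turn out to be useful in combination. Suppose that $k\le d^{1-\beta}$ for a fixed $\beta>0$ and that $k\delta^2\le\sqrt d$. Neither resource alone then improves on randomized single-copy measurements by more than a constant, while together they save a factor $k^{1/4}$. Collective measurements estimate the direction of the deviation faster, and feedback lets the second stage measure that direction alone.

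Some questions remain open. Our constants are not optimized, and we have no exact expression for $\xi_k$ with $k\ge2$ comparable to that of [1] for $k=1$. We do not know whether the factor $\Lambda$ for randomized tests can be removed. Finally, Theorem 6 treats each state but only small deviations, whereas Theorem 9 treats all $\delta\le\delta_0$ but only the worst state. It would be interesting to find a formula that is sharp for each state at finite precision.
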